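# The Maximum Clique Problem in Three-Dimensional Unit Ball Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unit ball graph is the intersection graph of congruent balls in $\mathbb R^3$. Solving MAXIMUM CLIQUE in such a graph amounts to finding, among $n$ points in space, a largest subset of diameter at most 1. The problem is polynomial in the plane and NP-hard in dimension 4. In dimension 3, the best published exact algorithm takes time $2^{\tilde O(n^{2/3})}$. We show that, given the points, a maximum clique can be found in randomized polynomial time. The problem is therefore not NP-hard unless RP = NP. We also obtain a fully polynomial randomized approximation scheme for the weighted version.

## 1 Introduction

A *$d$-dimensional unit ball graph* has points of $\mathbb R^d$ as vertices, two of them being adjacent when their distance is at most 1. Equivalently, it is the intersection graph of the balls of diameter 1 centred at these points. For $d=2$ one speaks of *unit disk graphs*. MAXIMUM CLIQUE asks for a largest set of pairwise adjacent vertices, and MAXIMUM WEIGHTED CLIQUE for a heaviest one.

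The complexity of these problems in a geometric class can often be read off from the complements of its graphs. The work of Francis, Gonçalves and Ochem [8] on multiple interval graphs uses this in both directions. When the complements include the 2-subdivisions or the 4-subdivisions of all graphs, the problem is APX-hard. When a few guesses leave a graph with bipartite complement, a matching computation finds its maximum clique. The second idea, also used by Butman et al. [4], underlies the exact algorithm of Clark, Colbourn and Johnson [5] for unit disk graphs.

Dimension 3 has resisted both approaches. Afshani and Chan [1] gave a 2.553-approximation. Bonamy et al. [3] proved that any two odd cycles in the complement of a unit ball graph are joined by an edge, which rules out the usual subdivision argument. They deduced an efficient approximation scheme and an exact algorithm with running time $2^{\tilde O(n^{2/3})}$. They also proved NP-hardness for unit balls in dimension 4, and for balls of nearly equal radii in dimension 3. Keil and Mondal [10] gave a polynomial algorithm for points lying on a bounded number of parallel planes. The following question was left open in [3].

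- Can MAXIMUM CLIQUE be solved in polynomial time in three-dimensional unit ball graphs?

We show that it can, using randomization.

**Theorem 1.** *There is a randomized polynomial-time algorithm that, given $n$ points of $\mathbb Q^3$, returns a subset of diameter at most 1 which has maximum size with probability at least $2/3$.*

We too guess until the complement can be treated by matching methods, but we guess in small steps. Each step succeeds with constant probability and reduces by a constant factor the gap between the stability number and its matching bound. Thus $O(\log n)$ steps suffice.

Several ingredients come from earlier work. This gap is the measure used in parameterized algorithms for vertex cover [11]. Our cuts are of the skew-symmetric kind used in [14], and Lemma 2 is a form of the persistency theorem of Nemhauser and Trotter [13]. Drawing cycles on the sphere of directions, and cutting around a shortest odd cycle, are ideas from [3]. Lemma 6 is inspired by the way Fox and Pach [7] extract ordered subcurves from a dense string graph.

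Section 3 derives Theorem 1 from a statement about a single step. Sections 4, 5 and 6 provide a packing of odd cycles, a grid of curves, and a flow argument that identifies vertices outside an optimal solution. Section 7 combines them. We end with some open questions.

## 2 Preliminaries

Let $G$ be the complement of the given graph, so that $uv$ is an edge when $|u-v|>1$. We look for a stable set of maximum size $\alpha(G)$. By trying each point as a member of the solution and deleting its neighbours, we may assume that all points lie in a ball of radius 1.

A *fractional perfect matching* is a nonnegative edge weighting $y$ with total 1 at each vertex. One exists if and only if $|N(S)|\ge|S|$ for every stable set $S$. The theorem of Nemhauser and Trotter [13] reduces the stable set problem, in polynomial time, to an induced subgraph that has one. We therefore assume that $G$ has one. If $G$ has $n$ vertices, its *deficiency* is the integer
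$$k=n-2\alpha(G)\ge0 .$$

### 2.1 Cuts in the double cover

The bipartite graph $H$ has two *nodes* $v^+,v^-$ for each vertex $v$, and edges $u^+v^-$ and $v^+u^-$ for each edge $uv$. For a node set $P$, let $P^+$ and $P^-$ be its plus and minus nodes, which we also regard as sets of points. Its *mirror* $\bar P$ is obtained by changing all signs. Two node sets *touch* if an edge joins them. The *lift* of an odd cycle of $G$ is the cycle of twice its length that covers it in $H$.

Fix a fractional perfect matching $y$. Replace each edge $u^+v^-$ by an arc $u^+\to v^-$ of infinite capacity and an arc $v^-\to u^+$ of capacity $y_{uv}$. For every node set $Y$,
$$|Y^+|-|Y^-|=(\text{finite capacity entering }Y)-(\text{finite capacity leaving }Y).\tag{1}$$

Let $d(F)$ be the total capacity entering $F$. This function is submodular, and it is unchanged when $F$ is replaced by the complement of $\bar F$. Call $F$ *closed* if $d(F)$ is finite, that is, if $F$ contains all neighbours of its minus nodes. In that case $d(F)=|F^+|-|F^-|$. A closed set disjoint from its mirror is *consistent*.

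A maximum stable set $I$ colours the nodes. Those of
$$R=\{v^+:v\notin I\}\cup\{v^-:v\in I\}$$
are *red*, and the others are *blue*. The set $R$ is consistent and $d(R)=k$.

**Lemma 1.** *Let $Y$ be a set of blue nodes inside a consistent set. If $Y$ contains every blue neighbour of its minus nodes, then $(I\setminus Y^+)\cup Y^-$ is stable and has size $|I|-|Y^+|+|Y^-|$.*

*Proof.* The minus nodes of a consistent set form a stable set of $G$. The neighbours of $Y^-$ in $I$ all belong to $Y^+$. Finally, $Y^+\subseteq I$ and $Y^-\cap I=\emptyset$. ∎

Among the sets that contain $Z$ and avoid $\bar Z$, let $\langle Z\rangle$ be the smallest minimizer of $d$. Put $\rho(Z)=d(\langle Z\rangle)$, with $\rho(Z)=\infty$ if no such set is closed. Both are computed by a maximum flow. When $\rho(Z)$ is finite, the symmetry of $d$ shows that $\langle Z\rangle$ is consistent.

**Lemma 2.** *Let $Z$ be red.*

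*(a) The set $\langle Z\rangle$ is red, and $\rho(Z)\le k$.*

*(b) Deleting the vertices that have a node in $\langle Z\rangle$ leaves a graph $G'$ with a fractional perfect matching and deficiency $k-\rho(Z)$. Adding $\langle Z\rangle^-$ to a maximum stable set of $G'$ gives one of $G$.*

*(c) If $Z$ touches a red set $Z'$, then $Z$ meets $\langle Z'\rangle$ or $Z'$ meets $\langle Z\rangle$.*

*Proof.* Put $F=\langle Z\rangle$. Since $R$ is a candidate, $d(F)\le k$. Lemma 1 applied to $Y=F\setminus R$ gives $|Y^-|\le|Y^+|$. Hence $d(F\cap R)\le d(F)$, and so $F\subseteq R$.

It follows that $\alpha(G)=|F^-|+\alpha(G')$, which gives the deficiency. If a stable set $S$ of $G'$ had $|N_{G'}(S)|<|S|$, we could decrease $d(F)$ by adding the minus nodes of $S$ and the plus nodes of $N_{G'}(S)$. This proves (b).

Part (c) holds because both sets $\langle Z\rangle,\langle Z'\rangle$ are closed. ∎

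### 2.2 Shadows

The *direction* of the edge $u^+v^-$ is the unit vector $(u-v)/|u-v|$. A *triple* is a path of $H$ on three nodes. Its *geodesic* is the shortest curve on the unit sphere between the directions of its two edges.

The *shadow* of a node set $P$ is the union of the directions of the edges, and the geodesics of the triples, of $H[P]$. A connected set has a connected shadow. The geodesics along a path form its *curve*.

We use ball hulls, for which see [2]. For a nonempty set $S$ of input points, let $D(S)$ be the intersection of the balls of radius 1 centred in $S$. It is nonempty. Put $S^*=D(D(S))$. We need two standard facts.

- **(H1)** If all distances between $S$ and $T$ are at most 1, the same holds for $S^*$ and $T^*$.
- **(H2)** For any point $u$, the set $\Omega(u,S)$ of unit vectors $\xi$ such that $(u-z)\cdot\xi>1$ for some $z\in S^*$ is an intersection of open hemispheres.

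The first follows from $D(S^*)=D(S)$. For the second, let $p$ maximize $p\cdot\xi$ over $D(S)$. Every $z\in S^*$ satisfies $z\cdot\xi\ge p\cdot\xi-1$, and we claim that $p-\xi\in S^*$. This is clear if $D(S)=\{p\}$. Otherwise $\xi=\sum\lambda_s(p-s)$, summed over points $s\in S$ at distance 1 from $p$, with $\lambda_s\ge0$ and hence $\sum\lambda_s\ge1$. For $x\in D(S)$ we have $2(x-p)\cdot(p-s)\le-|x-p|^2$, and summing gives $|x-(p-\xi)|\le1$. So $\xi\in\Omega(u,S)$ exactly when $(u-x)\cdot\xi>0$ for all $x\in D(S)$.

For a set $P$ with nodes of both signs, let $\Sigma(P)$ be the set of unit vectors $\xi$ such that $(x-z)\cdot\xi>1$ for some $x\in(P^+)^*$ and $z\in(P^-)^*$.

**Lemma 3.** *The shadow of $P$ lies in $\Sigma(P)$. If $\Sigma(P)$ meets $\Sigma(P')$, then $P$ touches $P'$.*

*Proof.* The geodesic of $v^-u^+w^-$ lies in $\Omega(u,\{v,w\})$ by (H2). The other triples are mirrors of these.

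If $(x-z)\cdot\xi>1$ and $(x'-z')\cdot\xi>1$, then $|x-z'|>1$ or $|x'-z|>1$. Now (H1) gives an edge. ∎

The curve of a lift is closed and antipodally symmetric. Any two such curves meet, as they project to noncontractible curves of the projective plane. So any two lifts touch, as was shown in [3].

**Lemma 4.** *Let $\gamma$ be the curve of a path $w_1^-u_1^+q^-u_2^+w_2^-$. Let $\tau$ be a node set that touches none of $w_1^-,q^-,w_2^-$ and whose shadow meets $\gamma$ at $\xi$. Then the part of $\gamma$ from $\xi$ to one of its ends lies in $\Sigma(\tau^-\cup\{w_1^-,u_1^+,u_2^+,w_2^-\})$.*

*Proof.* Take $x\in(\tau^+)^*$ and $z\in(\tau^-)^*$ with $(x-z)\cdot\xi>1$. By (H1), every $z'\in\{w_1,q,w_2\}^*$ is within distance 1 of $x$, so $(z'-z)\cdot\xi>0$.

Suppose that $\xi$ is on the first geodesic. Some such $z'$ satisfies $(u_1-z')\cdot\xi>1$. Hence $\xi\in\Omega(u_1,\tau^-\cup\{w_1\})$. This set also contains the first end of $\gamma$, and (H2) applies. The last geodesic is symmetric.

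Suppose that $\xi$ is on the middle geodesic. The linear form $\zeta\mapsto(q-z)\cdot\zeta$ is positive at $\xi$. It is therefore positive from $\xi$ to one end of this geodesic, say the direction $\xi_1$ of $u_1^+q^-$. This part lies in $\Sigma(\{u_1^+,u_2^+,q^-\})$, and thus in $\Sigma(\{u_1^+,u_2^+\}\cup\tau^-)$. Also $\xi_1\in\Omega(u_1,\tau^-)$, so we finish as in the first case. ∎

## 3 The algorithm

The *gain* of a node set $Z$ is $\rho(Z)$ if $Z$ is red for some maximum stable set, and 0 otherwise.

**Theorem 2.** *There are a constant $\kappa>0$ and a randomized polynomial-time procedure that, when $k>0$, returns a node set of expected gain at least $\kappa k$.*

*Proof of Theorem 1.* We have $k=0$ exactly when some stable set meets every edge with $y_e>0$, and such a set is maximum. We look for one by solving a 2-SAT instance. If there is none, we apply Theorem 2, reduce the graph as in Lemma 2(b), and repeat.

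A gain never exceeds $k$, so each round has gain at least $\kappa k/2$ with probability at least $\kappa/2$. After $O(\log n)$ such rounds, $k=0$. A run limited to this many rounds therefore finds a maximum stable set with probability $n^{-O(1)}$. We make polynomially many runs and keep the largest stable set found. ∎

Repeating points according to rounded weights gives the following.

**Corollary 1.** *Given the points, MAXIMUM WEIGHTED CLIQUE in three-dimensional unit ball graphs has a fully polynomial randomized approximation scheme.*

The next four sections prove Theorem 2. The procedure chooses uniformly among boundedly many options, so it suffices that one option has expected gain $\Omega(k)$. In that event we say that *we are done*. If a step is undefined, the procedure returns the empty set.

## 4 Packing odd cycles

**Lemma 5.** *One can compute in polynomial time a fractional perfect matching $y$ and a family of chordless odd cycles with positive weights $w(C)$, such that $\sum_{C\ni e}w(C)\le y_e$ for every edge $e$, and the total weight $\Lambda$ satisfies $k/320\le\Lambda\le k/2$.*

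*Proof.* Maximize $\sum x_v$ over real vectors, subject to $x_u+x_v\le1$ for the edges and $x(C)\le(|C|-1)/2$ for the odd cycles. This program and its dual can be solved in polynomial time [9]. A dual optimum consists of $y^0,\lambda\ge0$ with
$$\sum_{e\ni v}y^0_e+\sum_{C\ni v}\lambda_C=1\quad\text{for all }v.$$
A cycle with a chord can be replaced by a shorter odd cycle and a matching of its other vertices. Put $w(C)=\lambda_C/2$ and $y_e=y^0_e+\sum_{C\ni e}w(C)$. The optimum value is $n/2-\Lambda$, so $\Lambda\le k/2$.

Take an optimal $x$ and give each edge the length $s_{uv}=1-x_u-x_v$. Odd cycles have length at least 1, and $\sum y_es_e=\Lambda$. For a stable set $J$, the edges that $J$ misses have $y$-weight $n/2-|J|\ge k/2$. It therefore suffices to construct a random $J$ that misses each edge $e$ with probability at most $160s_e$.

We use three rounds. Each uses a function $\varphi$ on the nodes of the undecided vertices and a random threshold $r$, such that
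$$\varphi(v^-)\le\varphi(u^+)\le\varphi(v^-)+2s_{uv}\ \text{ for every edge},\qquad \varphi(v^+)+\varphi(v^-)\ge2r .$$
Accept $v$ if $\varphi(v^+)<r$, and reject it if $\varphi(v^-)<r$. No vertex is both accepted and rejected, and the neighbours of accepted vertices are rejected. Call an edge *spoiled* if one end is rejected in this round and the other is not accepted. If $r$ is uniform in an interval of length $h$, this has probability at most $4s_e/h$.

In the first round, take $\varphi_0(v^\pm)=\mp(x_v-1/2)$ and $r\in[-1/24,0]$. In the graph $G_1$ of vertices left undecided, $|\varphi_0|\le1/24$ and edges have length at most $1/12$.

If $G_1$ is not bipartite, let $C$ be a shortest odd cycle of $G_1$, of length $\ell\ge1$. Cover its vertices by two paths of length at most $\ell/2$, and lift them to paths $K_1,K_2$ in the double cover of $G_1$. There, every node is at distance at least $\ell$ from its mirror, so $K_i$ is at distance at least $1/2$ from $\bar K_i$. The other two rounds can thus use $\varphi_0+\mathrm{dist}(K_i,\cdot)$ and $r\in(1/8,1/4]$.

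These rounds decide every vertex on or adjacent to $C$. As any two lifts touch, the remaining graph is bipartite, and we accept one side. Every missed edge was spoiled in the first round that decided one of its ends. This has probability at most $(96+32+32)s_e$. ∎

From now on $y$ is this matching, and "cycle" means a member of this family. Subpaths of a lift inherit the weight of the cycle. A lift that meets a consistent set has an edge with exactly one end in it. Hence, whenever $\rho(Z)$ is finite,
$$\text{the cycles whose lifts meet }\langle Z\rangle\text{ have total weight at most }\rho(Z).\tag{2}$$
Similarly, since $d(R)=k$, if a family of subpaths uses each edge of each lift at most $h$ times, then
$$\text{its bichromatic members have total weight at most }hk.\tag{3}$$

## 5 Grids of curves

All curves are piecewise geodesic. An *$L$-grid* consists of a topological quadrilateral whose interior is embedded in the sphere, disjoint simple cross-cuts $a_0,\dots,a_L$ from top to bottom, and disjoint simple cross-cuts $b_0,\dots,b_L$ from left to right. Both families are listed in order.

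Column $i$ is the region between its *sides* $a_{i-1}$ and $a_i$. A *rung* is a cross-cut of the column joining its sides. A *slice* is the part of the column between two disjoint rungs, its *ends*. A curve *traverses* a column or a slice if it has a subcurve inside it joining its two ends. We use the same word for shadows that contain such a curve, and for paths. Rows are treated symmetrically.

Below, $o(1)$ denotes a quantity that tends to 0 with $\delta$.

**Lemma 6.** *For every $p>0$ there is $c>0$ such that the following holds for every $L$ and all sufficiently small $\delta$. Let $\mathcal A,\mathcal B$ be probability distributions on finitely many curves. Suppose that random members of different families meet with probability at least $p$, and random members of the same family meet with probability at most $\delta$.*

*From $O(L)$ independent samples one can construct, with probability bounded below in terms of $p$ and $L$, an $L$-grid such that:*

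- *each $a_i$ lies in a sample from $\mathcal A$, and each $b_j$ in a sample from $\mathcal B$;*
- *each column is traversed by a fraction at least $c/L$ of $\mathcal A$, and each row by a fraction at least $c/L$ of $\mathcal B$.*

*Proof.* For disjoint curves $B_1,B_2$, let $A[B_1,B_2]$ be the subcurve of $A$ that ends at its first meeting with $B_2$ and starts at its last earlier meeting with $B_1$, if these exist. If three disjoint curves meet $A$, they can be numbered so that $B_3$ meets $A[B_1,B_2]$. Indeed, let $B_2$ be the last of the three to appear along $A$, and let $B_1$ be the last to appear when walking back from there.

Draw three curves from each family and put $A_i'=A_i[B_1,B_2]$. By Jensen's inequality, $B_3$ meets $A'_1$ with probability at least $p^3/6-o(1)$. Apply the same argument to the three curves $A_i'$ along $B_3$. With probability at least some $p'>0$ depending only on $p$, the samples from each family are pairwise disjoint and $B_3'=B_3[A_1',A_2']$ meets $A_3'$.

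The curves $B_1,A_1',B_2,A_2'$ form a ring in which consecutive curves share one point and opposite curves are disjoint. Exactly two faces are incident with two opposite curves. Each of them, cut open along its boundary, is a quadrilateral. In the event above, $A_3'$ and $B_3'$ cross the same one in the two directions.

Sample the ring and choose one of these faces at random. With probability at least $p'/4$, it is crossed from top to bottom by a fraction at least $p'/4$ of $\mathcal A$, and from left to right by such a fraction of $\mathcal B$.

Discard the curves that meet more than a fraction $\sqrt\delta$ of their own family. Every remaining curve has probability at most $\sqrt\delta$, because it meets itself. Order the top-to-bottom subcurves by their top ends, and split them into $2L+1$ consecutive groups of nearly equal measure, numbered from 0.

With probability bounded below, $L+1$ further samples fall in groups $0,2,\dots,2L$ and are pairwise disjoint. Erasing their loops gives $a_0,\dots,a_L$. All members of group $2i-1$, except for measure $2\sqrt\delta$, avoid $a_{i-1}$ and $a_i$, and so traverse column $i$. The rows are obtained in the same way. ∎

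A column and a row may cross many times. The next lemma selects one crossing.

**Lemma 7.** *One can compute a slice $V_{ij}$ of column $i$ and a slice $V'_{ij}$ of row $j$, for all $i,j$, such that every curve traversing $V_{ij}$ meets every curve traversing $V'_{ij}$. The slices chosen in one column, or in one row, have disjoint interiors.*

*Proof.* The curves $b_{j-1}$ and $b_j$ cut the column along noncrossing chords, and each supplies at least one rung. Choose two consecutive rungs, one from each curve, and let $V_{ij}$ be the slice between them. The other chords in this slice return to the side they leave. So one face $K$ is incident with both ends of $V_{ij}$.

This face lies in the row, and it is also a face of the row cut along $a_{i-1}$ and $a_i$. The left and right parts of its boundary run from $b_{j-1}$ to $b_j$. They therefore contain rungs of the row, lying in $a_{i-1}$ and in $a_i$ respectively. Let $V'_{ij}$ be the slice between these rungs.

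If a curve traversing $V'_{ij}$ leaves the closure of $K$, it returns through the same chord. It thus has a subcurve in the closure of $K$ from $a_{i-1}$ to $a_i$. This subcurve meets every curve traversing $V_{ij}$.

Finally, a rung strictly inside $V_{ij}$ meets $K$, whereas no $b_l$ does. The slices of a column are distinct, so their interiors are disjoint. The same argument applies to rows. ∎

We call these slices *cells*.

## 6 Zones

Put $\varepsilon=10^{-3}$, and let $\delta>0$ be a constant. A minus node is *fat* if the cycles whose lifts it touches have weight at least $\delta k$. By (2), a red set that contains a fat node has gain at least $\delta k$.

Let $W$ be a consistent set and $X$ its set of blue nodes. In this section, $I$ is chosen so that $X$ is minimal under inclusion.

A *zone* consists of sets $U\subseteq W^+$ and $S\subseteq W^-$ and a linearly ordered family of *threads* of total weight $m>0$. The threads are subpaths of distinct lifts, and they lie in $W\setminus S$. Each thread $T$ has a distinguished plus node $z_T$, and some plus node outside $U$. If $z_T\in U$, walk along $T$ from $z_T$ to a first plus node outside $U$, and let $t_T$ be the minus node just before it. We require three conditions.

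- **(Z1)** If $z_T$ is blue, all plus nodes of its component in $H[X\setminus S]$ lie in $U$.
- **(Z2)** Let $P$ be a path in $U\cup W^-$ that ends at $t_T$ and meets $S$ exactly in its first node. Either that node is fat, or $P\cup T$ touches all threads on one side of $T$ in the order, except for weight $\varepsilon m$.
- **(Z3)** The threads that are not red have weight at most $\varepsilon m$. The arcs with head in $U$ that enter $W$ or $R$ have total capacity at most $\varepsilon m$.

**Lemma 8.** *Given a zone, one can return in polynomial time a set of expected gain $\Omega(\min(m,\delta k))$.*

*Proof.* Call a thread *cheap* if $\rho(T)<\varepsilon m$. If the red threads that are not cheap have weight at least $\varepsilon m$, return a random thread. So assume that all threads, except for weight $2\varepsilon m$, are cheap and red.

Let $S_0$ consist of the nodes of $S$ that lie in $\langle T\rangle$ for cheap threads $T$ of total weight more than $\varepsilon m$. By (Z3), one of those threads is red. Hence $S_0$ is red by Lemma 2(a).

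Form a network on $U\cup(W^-\setminus S_0)$, keeping the arcs among these nodes. Add a source with an infinite arc to each node of $S\setminus S_0$. Every arc entering $W$ with head in $U$ is redirected to start at the source. For each $t_T$, add an arc of capacity $w(T)$ to a sink. Compute a maximum flow, whose value is at most $m$.

*Case 1: the value is less than $m/2$.* Let $K$ be the sink side of a minimum cut. A thread with $z_T\in U\setminus K$ contributes its weight to the cut. So the nodes $z_T$ outside $U\setminus K$ belong to threads of weight more than $m/2$. We show that these nodes are red. Their gain then exceeds $m/2$ by (2).

If $z_T\notin U$, it is red by (Z1). Suppose that $z_T\in K$ is blue, and let $Y$ be its component in $H[X\cap K]$. Note that $Y$ avoids $S$. A blue neighbour of a minus node of $Y$ lies in $W$, hence in $U$ by (Z1). It lies in $K$ because no infinite arc is cut. So it belongs to $Y$.

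A finite arc entering $Y$ has a blue tail, since $R$ is closed. This tail is outside $W$ or on the source side. The arc is therefore cut, and saturated. No flow returns to the source side, and no infinite arc goes from $Y$ to $K\setminus Y$. Thus the flow leaves $Y$ only along finite arcs into $U$ and along sink arcs. Each sink arc stands for part of the capacity of a finite arc whose head is outside $U$.

By (1), $|Y^+|\le|Y^-|$. Lemma 1 gives a maximum stable set whose blue nodes in $W$ are $X\setminus Y$. This contradicts the choice of $I$.

*Case 2: the value is at least $m/2$.* Decompose the flow into paths, shortening each path that meets $S$ so that it starts at its last node in $S$. We return a random path, chosen in proportion to its flow.

By (Z3), flow at most $2\varepsilon m$ uses a redirected arc, enters $R$, or ends on a thread that is not red. The other paths are red and start in $S\setminus S_0$. Call $T$ *central* if the threads on each side of it, counting $T$ itself, have weight at least $m/8$. Less than $m/4$ of the flow ends on noncentral threads. So red paths from $S\setminus S_0$ to central threads carry flow at least $m/5$.

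If half of this flow starts at fat nodes, the expected gain is at least $\delta k/10$. Otherwise, consider the pairs $(P,T')$ in which $P$ is such a path, ending on $T$, and $P\cup T$ touches $T'$. By (Z2), their product weight is at least $m^2/90$. Remove the following pairs.

- Those where $T$ or $T'$ fails to be cheap and red. They have weight at most $4\varepsilon m^2$.
- Those where $T$ touches $T'$. By Lemma 2(c) and (2), they have weight at most $2\varepsilon m^2$.
- Those where $P$ starts in $\langle T'\rangle$. By the definition of $S_0$, they have weight at most $\varepsilon m^2$.
- Those where $P$ enters $\langle T'\rangle$. As $T'$ is cheap, they have weight at most $\varepsilon m^2$.

Weight at least $3\varepsilon m^2$ remains. In each remaining pair, $P$ touches $T'$ and avoids $\langle T'\rangle$, so $T'$ meets $\langle P\rangle$. By (2), the expected gain is at least $3\varepsilon m$. ∎

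## 7 Proof of Theorem 2

Fix a maximum stable set $I$. We show that either a simple random choice has large gain, or the cycles form a grid that contains a zone.

A vertex is *heavy* if it has neighbours on cycles of total weight at least $\eta k$, and *light* otherwise. There are two cases, according to whether at least half of the cycle weight is free of heavy vertices. In each case the constants are chosen in the order $M,p,L,\delta$. The light case takes $\eta=\delta$, which fixes $\eta$. The heavy case then chooses its own constants.

Both cases cut the lifts in the same way. Suppose that each lift carries *marks* of total mass at most 1, with mass at most $1/M$ on each node. Cut it into $O(M)$ induced paths, called *segments*, so that every node is an inner node of exactly one segment, and the inner nodes of each segment carry mass at most $2/M$. By (3), the weighted mass inside bichromatic segments is at most $4k/M$. We add the mirrors of all segments to the family.

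A red segment $P$ is *thin* if $\rho(P)<\delta k$, and a blue segment is thin if its mirror is. If the monochromatic segments that are not thin have weight at least $\delta k$, we return a random segment and are done. Assume otherwise.

By Lemma 2(c) and (2), the touching pairs of thin segments of equal colour have product weight $O(\delta k^2)$. After ignoring segments of weight $o(k)$, every thin segment therefore touches thin segments of its own colour of weight only $o(k)$.

The procedure does not know the colours. However, it draws boundedly many segments, and with constant probability they all fall in the intended families.

In each case we construct a grid and select some of its columns, or antipodal images of rows, as *corridors*. Each corridor receives a node set called its *fence*, and some nodes are declared *tame*. For $m_0=c'k/L$, with $c'>0$ independent of $L$ and $\delta$, the following will hold.

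- **(P1)** The fence is red and tame, and its shadow contains the sides of the corridor. Each of its nodes lies in a triple of the fence whose geodesic has a point outside the interior of the corridor.
- **(P2)** The corridor is traversed by tame subpaths of distinct lifts that do not touch the fence and have total weight at least $m_0$.
- **(P3)** No cell is traversed by the shadow of at most six tame nodes.
- **(P4)** Suppose that tame subpaths of distinct lifts traverse a cell, and that the blue ones have weight at least $k/L^2$. Then the mirror of a random one has expected gain $\Omega(k)$.

For columns, the fence $\Gamma$ is the union, over $i$, of a minimal subpath of the sampled red segment whose shadow contains $a_i$. Such a subpath is induced. By Lemma 3, two of its geodesics can meet only if their middle nodes are at distance at most 3. Since $a_i$ is connected and meets the first and last geodesics, every node lies in a triple whose geodesic meets $a_i$. This gives the last part of (P1).

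### 7.1 Light cycles

Suppose that the cycles without heavy vertices have weight at least $\Lambda/2$, and cut only these. For each pair $C,C'$ of them, choose a common point of the curves of their lifts. On the lift of $C$, put mass $w(C')/k$ on the middle node of a geodesic through that point, and symmetrically for $C'$. By Lemma 3, each node receives mass less than $3\eta$.

These pairs have product weight at least $\Lambda^2/4$. Those with a mark inside a bichromatic segment have weight at most $8k^2/M$. Choose $M$ large. Then a random thin red segment and a random thin blue segment have meeting curves with probability at least an absolute constant $p$.

Apply Lemmas 6 and 7. Define the blue set $\Delta$ from the $b_j$ as $\Gamma$ was defined from the $a_i$. The corridors are the columns, with fence $\Gamma$, and the antipodal images of the rows, with fence $\bar\Delta$. The tame nodes are those of light vertices.

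Property (P1) holds. So does (P2), because the fence touches thin red segments of weight only $o(k)$. A shadow that traverses a cell meets the curves of cycles of weight at least $m_0$. Thus (P3) holds once $6\eta k<m_0$.

For (P4), the mirror of every blue member $P$ touches a fixed family of thin red segments $A$, taken from distinct cycles and of total weight at least $m_0$. For each $A$, the members whose mirrors meet $\langle A\rangle$ have weight less than $\delta k$. In all other pairs, $A$ meets $\langle\bar P\rangle$. Now (2) gives (P4) when $\delta<1/(2L^2)$.

### 7.2 Heavy cycles

Suppose instead that cycles of weight at least $\Lambda/2$ contain a heavy vertex. Choose one on each of these cycles, and let $\mu$ be the resulting probability distribution on vertices. By (2), if a vertex set $B$ avoids $I$, its plus nodes have gain at least $\mu(B)\Lambda/2$.

We use Matoušek's partition theorem [12]. Given $N$ points in $\mathbb R^4$ and $r\le N$, it computes in polynomial time a partition into classes of size $\Theta(N/r)$ such that every halfspace splits only $O(r^{3/4})$ classes.

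Apply it to the points $(v,|v|^2)$, repeated in proportion to rounded values of $\mu$. Neighbourhoods in $G$ become halfspaces. For a large constant $r$, we obtain boundedly many sets of measure $\Omega(1/r)$, such that every vertex $v$ with $\mu(N(v))\ge\delta$ is adjacent to the whole of one of them.

If one of these sets avoids $I$, we are done. Hence we may assume that
$$\mu(N(v))<\delta\quad\text{for every }v\in I.\tag{4}$$
If the vertices with $\mu(N(v))\ge\delta$ meet cycles of weight at least $\eta k/2$, we return their plus nodes and are done. Otherwise we cut only the cycles that avoid them.

For each such cycle and each vertex $q$ with a neighbour on it, put mass $\mu(q)$ on one node of the lift adjacent to $q^-$. Each node receives mass less than $\delta$, and the total weighted mass is at least $\eta k/2$. Take $M\ge16/\eta$.

A thin blue segment $P$ carries mass $O(\delta)$, because $\langle\bar P\rangle$ contains $q^+$ for every $q$ marked on it. It follows that a random thin red segment touches $q^-$, for $q$ drawn from $\mu$, with probability at least some $p_0>0$ depending only on $\eta$.

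Let $A_1,A_2$ be thin red segments that touch $q^-$ but not each other. Choose, by a fixed rule, edges $w_i^-u_i^+$ of $A_i$ with $u_i^+$ adjacent to $q^-$. Let $\gamma_q(A_1,A_2)$ be the curve of $w_1^-u_1^+q^-u_2^+w_2^-$. Segments are induced, and their vertices satisfy $\mu(N(v))<\delta$. By Lemma 3, two such curves defined by independent $q$'s on pairwise non-touching segments therefore meet with probability $O(\delta)$.

Draw five segments, and one vertex $q$ for each of their ten pairs. By Jensen's inequality, all fifty contacts occur with probability at least $p_0^{50}$. Except with probability $o(1)$, the five segments are pairwise non-touching and the ten curves are pairwise disjoint. Since $K_5$ is not planar, one of the ten curves then meets the curve of a third segment.

Consequently, we can sample two *anchors* $A_1,A_2$ such that, with constant probability, Lemma 6 applies with $p$ depending only on $\eta$. Here $\mathcal B$ consists of the curves $\gamma_q=\gamma_q(A_1,A_2)$, and $\mathcal A$ consists of the curves of the thin red segments that touch neither anchor.

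The corridors are the columns other than the first and last, with fence $\Gamma$. A minus node is tame if it is not fat. A node $v^+$ is tame if $\mu(N(v))<\delta$ and it touches neither anchor. The segments defining $\mathcal A$ are tame, so (P1) and (P2) hold.

**Claim.** *If the shadow of a tame set traverses a cell $V_{ij}$ of a corridor, then the set touches $q^-$ whenever $\gamma_q$ traverses row $j$.*

*Proof.* The geodesic of some triple $\tau$ of the set meets the traversing part of $\gamma_q$ inside the cell. Suppose that $\tau$ does not touch $q^-$. The subcurve given by Lemma 4 crosses the first or the last column. It therefore meets members of $\mathcal A$ from cycles of weight at least $m_0>2\delta k$. These segments do not touch the anchors, so by Lemma 3 they touch $\tau^-$. One of the at most two nodes of $\tau^-$ is then fat, a contradiction. ∎

Let $B_j$ be the set of vertices $q$ for which $\gamma_q$ traverses row $j$. Then $\mu(B_j)=\Omega(1/L)$, so the claim gives (P3) for small $\delta$. It also gives (P4), since for a blue member $P$ the set $\langle\bar P\rangle$ contains the plus nodes of $B_j$.

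If some $B_j$ avoids $I$, we are done. So we may assume that
$$B_j\cap I\ne\emptyset\quad\text{for every row }j.\tag{5}$$

### 7.3 Finding a zone

**The set $W$.** For each corridor and each cycle, choose, if possible, one tame subpath of the lift that traverses the corridor and does not touch its fence. Fix a traversing subcurve.

For every cell other than the first and last, consider this subcurve from its last visit to the upper end of the cell until its next visit to the lower end. The subpath that carries this part is a *piece*. Its first node is a *terminal*, with the weight of the cycle.

By (P3), the directions of the edges of a piece lie in the interior of the slice spanned by its cell and the two neighbouring cells. So each edge of a lift belongs to at most six pieces, and the bichromatic pieces have weight at most $6k$. By (P4), we may assume that the blue pieces have total weight at most $2k$. Hence the blue terminals have weight at most $8k$.

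Add the nodes of the fences as terminals of infinite weight. By a minimum cut, compute the smallest minimizer $W$ of
$$g(F)=d(F)+\sum_{\text{terminals }t}w(t)\big([t\notin F]+[\bar t\in F]\big).$$
We have $g(W)\le g(R)\le17k$. Like $d$, the function $g$ is unchanged when $F$ is replaced by the complement of $\bar F$. Thus $W$ is consistent.

Now replace $I$ by a maximum stable set whose set $X$ of blue nodes in $W$ is contained in the previous one and is minimal. Nodes of $W$ that were red stay red.

**Blocked cells.** In the light case, consider the sets
$$X_1=\{x\in X\cup\Delta: x\text{ does not touch }\Gamma\},\qquad X_2=\{x\in\bar X\cup\Gamma: x\text{ does not touch }\Delta\}.$$
The sets $X$ and $\bar X$ do not touch. Indeed, the neighbours of $X^+$ are blue and the neighbours of $X^-$ lie in $W$, while $\bar X$ is red and avoids $W$. Hence $X_1$ and $X_2$ do not touch either.

By Lemmas 3 and 7, for all $i,j$, either the shadow of $X_1$ does not traverse $V_{ij}$, or the shadow of $X_2$ does not traverse $V'_{ij}$. Taking mirrors exchanges the two situations. We may therefore assume that the first holds for at least $L^2/2$ cells $V_{ij}$, and we call these *blocked*.

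In the heavy case, all cells of the corridors are called blocked.

**The zone.** In each corridor, group the blocked cells into consecutive groups of seven. This gives $\Omega(L^2)$ groups. For a group, let $Q_1\subset Q_2\subset Q_3$ be the slices spanned by its cells 3–5, 2–6 and 1–7.

In the light case, a *wall* is a triple of $\Delta$ that does not touch $\Gamma$ and whose geodesic meets an end of $Q_1$.

Let $S$ consist of the nodes of $W^-$ that are fat or touch $\Gamma$. Let $U$ consist of the nodes $u^+\in W$ such that:

- $u^+$ does not touch $\Gamma$;
- $u^+$ has an edge to $W^-\setminus S$, and all such edges have their directions in $Q_1$;
- $u^+$ touches no wall in the light case, and is tame in the heavy case.

Restrict each chosen subpath to its traversal of $Q_2$, in the way used for pieces. It contains its terminal for cell 2. By (P3), the directions of its edges lie in the interior of $Q_3$.

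The *defect* of the group is the sum of two quantities:

- the weight of the terminals of cell 2 that lie outside $W\cap R$;
- the capacity of the arcs entering $W$ or $R$ that have their head in $U$ or their direction in the interior of $Q_3$.

Different groups have disjoint sets $U$, and slices $Q_3$ with disjoint interiors. The defects thus sum to $O(k)$, with an absolute constant. We guess a group of defect $O(k/L^2)$. For large $L$, this is at most $\varepsilon m_0/2$.

The restricted subpaths not contained in $W\cap R$ have weight at most the defect. Take as threads those contained in $W$, ordered by their starting points on the upper end of $Q_2$. They avoid $S$, they have weight $m\ge m_0/2$, and they satisfy (Z3).

By (P3), each thread has an edge whose direction lies in cell 4. Let $z_T$ be its plus end. Again by (P3), the first edge of the thread has its direction outside $Q_1$, so its plus end is outside $U$.

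**Condition (Z1).** Suppose that $z_T$ is blue, and let $Y$ be its component in $H[X\setminus S]$. The shadow of $Y$ has a point in cell 4. Blue plus nodes do not touch the red set $\Gamma$, so $Y$ does not touch $\Gamma$, and its shadow avoids the sides.

In the light case, $Y\subseteq X_1$. Its shadow traverses neither cell 3 nor cell 5, and so stays in $Q_1$. If $Y$ touched a wall $\tau$, the shadow of the connected set $Y\cup\tau\subseteq X_1$ would traverse one of these cells. Hence $Y^+\subseteq U$.

In the heavy case, $Y^+$ lies in the original stable set, for which the anchors are red. So $Y$ is tame by (4). By the claim and (5), its shadow traverses no cell. Again $Y^+\subseteq U$.

**Condition (Z2).** Let $P$ be a path as in (Z2) whose first node is not fat. That node touches a triple $\tau_0$ of $\Gamma$ as in (P1). Let $u^+\in U$ be the node preceding $t_T$ on the walk from $z_T$. The direction of $u^+t_T$ lies in $Q_1$, on the traversing curve of $T$.

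From this direction, follow the shadow backwards along $P$, and then through $\tau_0$ to a point outside the interior of the corridor. We use this route to reach a side within $Q_2$.

In the heavy case, all nodes involved are tame, and all edges of $P$ but the first have their directions in $Q_1$. Each stretch of the route between two such directions, and also the final stretch, lies in the shadow of at most six nodes. By (P3), the route stays in $Q_2$ until it meets a side.

In the light case, stop at the first point $\xi$ on the boundary of $Q_1$. If $\xi$ is not on a side, it lies on the geodesic of a triple $\tau$ of $\Delta$. By Lemma 3, $\tau$ touches $\tau_0\cup P\cup\{u^+\}$. A wall touches neither $\Gamma$ nor $U$. Nor does it touch $W^-$, because $W$ is closed and $\Delta\cap W=\emptyset$. So $\tau$ is not a wall, which means that it touches $\Gamma$.

By (P1) and (P3), the shadow of $\tau$ together with a triple of $\Gamma$ then leads from $\xi$ to a side within $Q_2$. The triple $\tau$ touches threads of weight at most $3\eta k$, which is at most $\varepsilon m$ for small $\eta$.

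In both cases, the traversing curve of $T$ is joined to a side within $Q_2$. The resulting connected set meets the curves of all threads on that side of $T$. No thread touches $\Gamma$, so Lemma 3 gives (Z2).

Lemma 8 now yields expected gain $\Omega(k)$. Every step is a linear program, a maximum flow, the partition of [12], or a computation in an arrangement of polynomially many geodesics spanned by rational vectors. This proves Theorem 2. ∎

## 8 Concluding remarks

The table summarizes the complexity of MAXIMUM CLIQUE in unit ball graphs given by their points.

| Dimension | Complexity | Reference |
|---|---|---|
| $d\le2$ | polynomial | [5] |
| $d=3$ | randomized polynomial | Theorem 1 |
| $d\ge4$ | NP-hard | [3] |

The exponent in Theorem 1 is a very large constant. Randomness is used to select paths of the right colour, and we do not know how to avoid it.

**Open question.** Is there a deterministic polynomial-time algorithm in dimension 3?

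Our grids are drawn from the coordinates. In the plane, coordinates are not needed; see [6] and the references there.

**Open question.** Can a maximum clique of a unit ball graph be found in polynomial time from the graph alone?

Repeating points solves the weighted problem exactly when the weights are polynomially bounded integers.

**Open question.** Is MAXIMUM WEIGHTED CLIQUE polynomial in unit ball graphs when the weights are written in binary?
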